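\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage{fullpage}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cpt}{\mathbb K}
\newcommand{\tC}{\mathrm C}
\newcommand{\U}{\mathrm U}
\newcommand{\B}{\mathrm B}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\E}{\mathrm E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\Csep}{\mathtt{SC^*}}
\newcommand{\NSH}{\mathtt{NSH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
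\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Homotopy theory inside simple $C^*$-algebras and chromatic homology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Sullivan conjecture, we construct a simple, separable, unital, nuclear $C^*$-algebra $V$ such that tensoring with $V$ is faithful on the homotopy category of simply connected finite complexes, even up to asymptotic homotopy. Consequently the stable homotopy category of finite complexes embeds faithfully in the subcategory of the noncommutative stable homotopy category generated by $V$. By the same method, every matrix algebra over a finite complex embeds in a simple nuclear $C^*$-algebra without losing any homotopy of its unitary group in a prescribed range. We then show that every infinite loop space with countable homotopy groups is weakly equivalent to the unitary group of a separable, nuclear, $\mathrm{KK}$-contractible $C^*$-algebra without finite-dimensional representations. Finally, for every prime and every chromatic height $h\geq 2$, we obtain a continuous triangulated homology theory that vanishes on all commutative, all stable and all $\mathcal Z$-stable $C^*$-algebras, but not on all simple nuclear ones.
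\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Noncommutative topology treats a separable $C^*$-algebra as the algebra of functions on a pointed space. Barnea, Joachim and Mahanta \cite{BJM} built a model category for these noncommutative spaces. They obtained $\KK$-theory, $\E$-theory and their connective variants by stabilizing and localizing it. The universal theory with excision for all extensions is the noncommutative stable homotopy category $\NSH$ of \cite{CH,Thom,MahNSH}.

Ordinary spaces enter this picture as commutative algebras. The algebras of greatest interest in operator algebra theory are at the opposite extreme: they are simple and infinite-dimensional, so they have no points and no finite-dimensional representations. For the familiar algebras of this kind, homotopy theory tends to collapse to $\K$-theory. To know what the larger framework contains beyond $\K$-theory, one has to answer the following questions.
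\begin{enumerate}[(i)]
\item How much of the homotopy theory of spaces can survive in simple nuclear $C^*$-algebras?
\item The most basic mapping space is that of $*$-homomorphisms $\tC_0(\RR)\to A$, which is the unitary group $\U(A)$. What can its homotopy groups be when $A$ has neither $\K$-theory nor finite-dimensional representations?
\item Are there continuous homology theories that are nontrivial on simple nuclear algebras and have nothing to do with $\K$-theory?
\end{enumerate}

The earlier work closest to these questions is the following.
\begin{enumerate}
\item After tensoring with the compact operators $\cpt$, the homotopy theory of finite connected complexes reduces to connective $\K$-theory, by Dadarlat--N\'emethi and Dadarlat--McClure \cite{DN,DM}.
\item Purely infinite simple nuclear algebras are classified by $\KK$-theory, by the theorem of Kirchberg and Phillips \cite{Phi}. Mahanta \cite{MahNSp,MahColoc} studied the parts of $\NSH$ cut out by strongly self-absorbing algebras. He proposed to look for algebraic descriptions of subcategories that lie away from ordinary spectra.
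\item If $A$ absorbs the Jiang--Su algebra $\cZ$, then the homotopy groups of $\U(A)$ are the $\K$-groups of $A$, by Jiang \cite{Jiang} (see also \cite{Hua}).
\item Arone, Barnea and Schlank \cite{ABS1,ABS2} described the noncommutative spectra built from matrix algebras, and raised the possibility of a noncommutative chromatic theory.
\item Villadsen \cite{Vil1,Vil2,Vil3} found that Euler class obstructions, of the kind first used by Dixmier and Douady \cite{DD}, can survive in simple inductive limits. This led to the examples of R{\o}rdam \cite{Ror} and Toms \cite{Toms}.
\end{enumerate}

Items (1)--(3) are instances of the collapse, and item (4) rests on finite-dimensional representations. Item (5) shows that the collapse is not total, but it preserves particular obstructions that characteristic classes can detect.

Our main result, Theorem \ref{t:main}, answers question (i) for maps of simply connected finite complexes: all of them can survive, and in a single algebra. We construct a simple, separable, unital AH algebra $V$ such that
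$$[Z',Z]\longrightarrow[[\tC_0(Z)\otimes V,\ \tC_0(Z')\otimes V]],\qquad f\longmapsto f^*\otimes\id_V,$$
is injective for all finite pointed complexes $Z'$ and $Z$ with $Z$ simply connected. The right hand side consists of homotopy classes of asymptotic morphisms. For instance, every nonzero element of $\pi_n(S^m)$, $m\geq2$, remains essential after tensoring with $V$, whereas tensoring with $\cpt$ already kills the Hopf map. The same theorem gives a faithful functor from simply connected finite complexes to simple AH algebras. It also embeds the stable homotopy category of finite complexes faithfully in the triangulated subcategory of $\NSH$ generated by $V$. That subcategory is therefore not algebraic (Corollary \ref{c:algebraic}).

The inductive systems that we use are essentially those of Villadsen \cite{Vil2}, which twist the point evaluations of Goodearl \cite{Good} by line bundles. What is new is the reason why obstructions survive. Adding a point evaluation twisted by the tautological bundle over $\CP^n$ approximates, for large $n$, the passage to \emph{homotopy} fixed points of an action of $\ZZ/p$ on a matrix algebra. The \emph{actual} fixed point algebra contains the previous stage as a direct summand. The Sullivan conjecture says that the two have the same $p$-adic homotopy theory. This applies to the solutions of any finite system of strict norm inequalities (Proposition \ref{p:persist}), and no characteristic class has to be found or computed.

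As a second application, Theorem \ref{t:unitary} embeds $\tC(W,M_m)$, for any finite complex $W$, in a simple unital AH algebra, injectively on the homotopy groups of the unitary group in any given finite range. In particular the group of components of the unitary group of a simple algebra can be nonabelian. Such an algebra is not $\K_1$-injective; see \cite{STW} for the question of whether this can happen. We claim no priority for the failure of $\K_1$-injectivity itself. We believe that an example based on a bordism obstruction has recently been announced by Toms, but we have not been able to consult it.

Theorem \ref{t:realize} answers question (ii): for every spectrum $X$ with countable homotopy groups there is a separable nuclear algebra $A_X$ of the required kind with $\U(A_X)\simeq\Omega^\infty X$. Thus every sequence of countable abelian groups occurs, and so do the stable homotopy groups of spheres. The key point is that the double suspension map of odd spheres is induced by a $*$-homomorphism. That homomorphism is modelled on the structure map of the first derivative in the calculus of Weiss \cite{Weiss}.

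Theorem \ref{t:chromatic} answers question (iii). Thomsen \cite{Thomsen} showed that the groups $\pi_*\U(A)$ form a homology theory indexed by the nonnegative integers. Applying the Bousfield--Kuhn functor gives a triangulated homology theory for each prime $p$ and height $h\geq1$. For $h\geq 2$ it vanishes on commutative, stable and $\cZ$-stable algebras. We show that it takes every $T(h)$-localized countable spectrum as a value, and that it is nonzero on a simple AH algebra.

\begin{rem}
Our functors are shown to be faithful; we do not assert that they are full. The algebras $A_X$ are not claimed to be simple, and we do not determine the exact range of $\U$ on simple algebras.
\end{rem}

{\bf Overview of the paper.} Section \ref{s:prelim} introduces spaces of solutions of norm inequalities and the $p$-adic obstructions attached to them. Section \ref{s:simple} proves that these obstructions persist in simple inductive limits and deduces the main theorem. Section \ref{s:loop} realizes infinite loop spaces as unitary groups. Section \ref{s:homology} treats the chromatic homology theories. The results from homotopy theory that we use are stated in Appendix \ref{a:homotopy}.

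\medskip
\noindent
{\bf Notations and conventions:} $\Csep$ is the category of separable $C^*$-algebras. A finite complex is a finite CW complex. If $Z$ is pointed, $\tC_0(Z)$ consists of the functions vanishing at the base point. We write $[Z',Z]$ for pointed homotopy classes and $\{Z',Z\}$ for stable ones. The asymptotic category has morphism sets $[[A,B]]$, and
$$\NSH(A,B)=\colim_k\,[[\tC_0(S^k)\otimes A,\ \tC_0(S^k)\otimes B]].$$
Vector bundles are complex and hermitian, and pullbacks along coordinate projections are not indicated. For a bundle $E$ over a finite complex $P$, we write $A(P,E)$ for the algebra of sections of $\End(E)$. An AH algebra is a sequential inductive limit of such algebras; it is separable and nuclear.

\section{Preliminaries: spaces of solutions}\label{s:prelim}

Spaces of $*$-homomorphisms do not commute with inductive limits in the target. In this section we replace them by spaces of approximate solutions, as is customary in shape theory \cite{Bla}.

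\subsection{Solution functors}

\begin{defn}
Let $Q$ be a finite set of noncommutative $*$-polynomials in $d$ variables without constant term. The associated \emph{solution functor} sends a $C^*$-algebra $A$ to the open set
$$Y(A):=\{x\in A^d\mid \|q(x)\|<1\text{ for all }q\in Q\}.$$
\end{defn}

This is a functor for all $*$-homomorphisms. We have $Y(A\oplus B)=Y(A)\times Y(B)$, and $Y(B)=Y(A)\cap B^d$ for a subalgebra $B\subseteq A$. The space $Y(M_r)$ is an open semialgebraic subset of a real vector space. Hence it is a smooth manifold with the homotopy type of a finite complex.

Let $E$ be a vector bundle over a finite complex $P$. The spaces $Y(\End E_b)$, $b\in P$, form a fibre bundle, which we denote by $Y(E)\to P$. Its space of sections is $Y(A(P,E))$.

\begin{lem}\label{l:continuous}
Let $Y$ be a solution functor.
\begin{enumerate}
\item The functor $\pi_0Y$ preserves sequential inductive limits.
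\item If $*$-homomorphisms $\phi,\psi:A\to B$ are equal in $[[A,B]]$, then they induce the same map $\pi_0Y(A)\to\pi_0Y(B)$.
\end{enumerate}
\end{lem}

\begin{proof}\
\begin{enumerate}
\item Let $A=\varinjlim A_j$. If a tuple in $A_j$ maps into $Y(A)$, then it maps into $Y(A_k)$ for large $k$, because there are finitely many inequalities and they are strict. Since $Y(A)$ is open and the images of the $A_j$ are dense, surjectivity follows. Suppose that two elements of $Y(A_j)$ are joined by a path in $Y(A)$. We may take the path to be polygonal, with vertices coming from some $A_k$. Applying the first observation to $\tC([0,1],A)=\varinjlim\tC([0,1],A_k)$ gives a path at a finite stage.
\item An asymptotic homotopy is a $*$-homomorphism
$$A\to\tC_b([1,\infty),\tC([0,1],B))/\tC_0([1,\infty),\tC([0,1],B)).$$
Given $y\in Y(A)$, lift its image to a tuple $(y_t)_{t\geq1}$. For large $t$, the tuple $y_t$ is a path in $Y(B)$. Its endpoints converge to $\phi(y)$ and $\psi(y)$, and $Y(B)$ is open. \qedhere
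\end{enumerate}
\end{proof}

Solution functors can encode an arbitrary finite complex in any given matrix size.

\begin{lem}\label{l:encode}
Let $Z$ be a finite pointed simplicial complex and let $r\geq1$. There are a solution functor $Y$, an element $y\in Y(\tC_0(Z)\otimes M_r)$ and a continuous map $\rho:Y(M_r)\to Z$ such that $\rho(\ev_z(y))=z$ for all $z\in Z$.
\end{lem}

\begin{proof}
Embed $Z$ in $\RR^n$ with the base point at the origin, and choose a retraction $O\to Z$ of an open neighbourhood. The algebra $D=\tC_0(Z)\otimes M_r$ is generated by the tuple $y=(z_l\otimes e_{ab})_{l,a,b}$, where the $z_l$ are the coordinate functions. Enumerate as $q_1,q_2,\dots$ the $*$-polynomials in this many variables that have coefficients in $\mathbb Q(i)$ and no constant term. Put
$$Y_N(A):=\{x\mid \|q_k(x)\|<\|q_k(y)\|+1/N\text{ for }k\leq N\}.$$
After rescaling the $q_k$ this is a solution functor, and $y\in Y_N(D)$.

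The closures of the sets $Y_N(M_r)$ decrease, and they are compact for large $N$. A point $x$ of their intersection satisfies $\|q_k(x)\|\leq\|q_k(y)\|$ for all $k$. So it is the image of $y$ under a $*$-homomorphism $D\to M_r$. Every such homomorphism is unitarily equivalent to some $\ev_z$, the zero homomorphism corresponding to the base point. Therefore the continuous map
$$t(x):=(\operatorname{Re}\operatorname{Tr}x_{l11})_{l}\in\RR^n$$
sends the intersection into $Z$, and $t(\ev_z(y))=z$. By compactness $t(Y_N(M_r))\subseteq O$ for some $N$. Take $Y=Y_N$, and let $\rho$ be $t$ followed by the retraction.
\end{proof}

\subsection{Unitary groups}\label{ss:unitary}
Let $\U(A)$ be the group of unitaries $u$ in the unitization of $A$ with $u-1\in A$. For unital $A$ it is isomorphic to the usual unitary group. By polar decomposition, $u\mapsto u-1$ identifies $\U(A)$ with a natural deformation retract of the solution space
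$$Y^{\U}(A):=\{x\in A\mid \|x+x^*+x^*x\|<1,\ \|x+x^*+xx^*\|<1\}.$$
For a finite pointed complex $Z$ we have $\U(\tC_0(Z)\otimes A)=\Map_*(Z,\U(A))$. By Lemma \ref{l:continuous}, each functor $\pi_i\U$ therefore preserves sequential inductive limits.

\subsection{Sections that differ at a prime}
Fix a prime $p$. Let $R_s$, $0\leq s\leq\infty$, be the stages of the Bousfield--Kan $\FF_p$-completion (Appendix \ref{ss:completion}). We regard a fibre bundle $\cY\to P$ as a diagram $b\mapsto\cY_b$ of spaces indexed by the $\infty$-groupoid of $P$. The homotopy limit of this diagram is the space of sections. It maps to
$$\Gamma_s(P;\cY):=\holim_{b\in P}R_s\cY_b.$$

\begin{defn}
Two sections of $\cY$ are \emph{$p$-distinct} if they have different images in $\pi_0\Gamma_\infty(P;\cY)$.
\end{defn}

\begin{rem}\label{r:distinct}
Sections that are $p$-distinct are not homotopic. By naturality, two sections are $p$-distinct as soon as one of the following holds:
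\begin{enumerate}
\item their images in $\pi_0\Gamma_s(P;\cY)$ differ for some finite $s$;
\item their pullbacks along some map $P'\to P$ are $p$-distinct;
\item their images under some map of bundles $\cY\to\cY'$ are $p$-distinct.
\end{enumerate}
\end{rem}

\section{Homotopy theory inside simple $C^*$-algebras}\label{s:simple}

In this section we prove that $p$-distinct solutions can be kept apart while an algebra is made simple.

\subsection{Persistence of obstructions}
Let $H$ denote the tautological line bundle over $\CP^n$. Let $E$ and $F$ be vector bundles over a finite complex $P$, and let $Y$ be a solution functor. Sections $\sigma$ of $Y(E)$ and $\tau$ of $Y(F)$ determine a block diagonal section $\sigma\oplus(\tau\otimes1_H)$ of
$$Y(E\oplus(F\otimes H))\longrightarrow P\times\CP^n.$$

\begin{prop}\label{p:persist}
Let $\sigma,\sigma'$ be $p$-distinct sections of $Y(E)$, and let $\tau,\tau'$ be arbitrary sections of $Y(F)$. Then $\sigma\oplus(\tau\otimes1_H)$ and $\sigma'\oplus(\tau'\otimes1_H)$ are $p$-distinct over $P\times\CP^n$ for all sufficiently large $n$.
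\end{prop}

\begin{proof}
Let $G$ be the group of $p$-th roots of unity and put $L_n=S^{2n+1}/G$, so that $\B G=\bigcup_nL_n$. The pullback of $H$ along $L_n\to\CP^n$ is the line bundle associated with a faithful character $\chi$ of $G$, compatibly in $n$. By Remark \ref{r:distinct} it suffices to show that the two sections are $p$-distinct over $P\times L_n$ for one value of $n$.

For $b\in P$, let $G$ act on $E_b\oplus F_b$ by $1\oplus\chi$. It acts by conjugation on
$$\cY_b:=Y(\End(E_b\oplus F_b)).$$
These $G$-spaces form a bundle over $P$. Their Borel constructions form a bundle $\cY$ over $P\times\B G$, whose restriction to $P\times L_n$ is the pullback of $Y(E\oplus(F\otimes H))$. Since $\chi$ is nontrivial, the fixed point algebra of $\End(E_b\oplus F_b)$ is $\End E_b\oplus\End F_b$. Thus
$$\cY_b^G=Y(\End E_b)\times Y(\End F_b).$$
Our two sections are induced by the sections $(\sigma,\tau)$ and $(\sigma',\tau')$ of the bundle of fixed points. The latter are $p$-distinct, as one sees by projecting to the first factor.

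Each $\cY_b$ is a smooth $G$-manifold, hence a finite-dimensional $G$-CW complex. By Theorem \ref{t:sullivan}, the natural map $R_\infty(\cY_b^G)\to(R_\infty\cY_b)^{hG}$ is a weak equivalence. Taking the homotopy limit over $P$ gives a weak equivalence
$$\holim_{b\in P}R_\infty(\cY_b^G)\xrightarrow{\ \simeq\ }\holim_{b\in P}(R_\infty\cY_b)^{hG}=\Gamma_\infty(P\times\B G;\cY).$$
So our two sections lie in different components of the right hand side.

It remains to pass to a finite stage. Homotopy limits commute with each other, so
$$\Gamma_\infty(P\times\B G;\cY)\simeq\holim_n\Gamma_n(P\times L_n;\cY).$$
The spaces $\cY_b$ have the homotopy type of finite complexes. Hence all homotopy groups of $R_n\cY_b$ are finite, at every base point. Induction over the finitely many cells of $P\times L_n$ shows the same for $\Gamma_n(P\times L_n;\cY)$. A tower of finite groups has trivial $\lim^1$. By the Milnor sequence, the map
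$$\pi_0\Gamma_\infty(P\times\B G;\cY)\longrightarrow\lim_n\pi_0\Gamma_n(P\times L_n;\cY)$$
is injective. Thus the two sections differ in $\pi_0\Gamma_n(P\times L_n;\cY)$ for some $n$.
\end{proof}

\subsection{Villadsen systems}

\begin{defn}\label{d:system}
Let $E_0$ be a vector bundle of constant positive rank over a nonempty finite complex $X_0$. A \emph{Villadsen system} starting at $(X_0,E_0)$ is obtained by successively choosing a point $x_j\in X_j$ and an integer $n_j\geq1$, and setting
$$X_{j+1}:=X_j\times(\CP^{n_j}\sqcup\{o\}),\qquad E_{j+1}:=E_j\oplus\big((E_j)_{x_j}\otimes H_j\big).$$
Here $H_j$ is the line bundle that is tautological over $\CP^{n_j}$ and equal to $\CC$ over the isolated point $o$. The algebras $A_j:=A(X_j,E_j)$ are connected by the unital embeddings
$$\phi_j(a)(x,w):=a(x)\oplus\big(a(x_j)\otimes1_{(H_j)_w}\big).$$
The system is \emph{dense} if, for every $i$ and every nonempty open $O\subseteq X_i$, the point $x_j$ projects into $O$ for infinitely many $j\geq i$.
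\end{defn}

The isolated points ensure that a new obstruction can be introduced at every stage.

Density puts no restriction on the integers $n_j$. Once $X_i$ has been constructed, fix a countable base of nonempty open sets for it, and reserve infinitely many later stages for each member of the base. The projections $X_j\to X_i$ are surjective, so $x_j$ can be chosen as required. In particular, $n_j$ may be chosen after $x_j$, and as large as we like.

\begin{lem}\label{l:simple}
The inductive limit of a dense Villadsen system is a simple unital AH algebra.
\end{lem}

\begin{proof}
A nonzero closed ideal of the limit contains a nonzero element $a$ of some $A_i$. Choose $j\geq i$ such that $a$ does not vanish at the projection of $x_j$. Then the image of $a$ in $A_j$ does not vanish at $x_j$. Its image in $A_{j+1}$ therefore vanishes nowhere, and generates $A_{j+1}$ as an ideal.
\end{proof}

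\subsection{The embedding theorem}

\begin{thm}\label{t:main}
There is a simple, separable, unital AH algebra $V$ with the following properties, for all finite pointed complexes $Z$ and $Z'$.
\begin{enumerate}
\item If $Z$ is simply connected, then $f\mapsto f^*\otimes\id_V$ is an injection
$$[Z',Z]\hookrightarrow[[\tC_0(Z)\otimes V,\ \tC_0(Z')\otimes V]].$$
\item The same formula defines an injection
$$\{Z',Z\}\hookrightarrow\NSH(\tC_0(Z)\otimes V,\ \tC_0(Z')\otimes V).$$
\end{enumerate}
Moreover, there is a faithful contravariant functor from the pointed homotopy category of simply connected finite complexes to the asymptotic category, all of whose values are simple unital AH algebras.
\end{thm}

\begin{proof}
It suffices to consider finite simplicial complexes. Up to isomorphism of complexes and homotopy of maps, there are countably many pairs of non-homotopic pointed maps with simply connected target. List representatives as
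$$f_j,g_j:Z_j'\to Z_j,\qquad j\geq0.$$
As $Z_j$ is simply connected, $f_j$ and $g_j$ are not freely homotopic either. By Theorem \ref{t:hasse} there is a prime $p_j$ such that they are $p_j$-distinct, as sections of the trivial bundle with fibre $Z_j$.

We shall construct a dense Villadsen system starting with the trivial line bundle over a point, and put $V=\varinjlim A_i$. For any such system and any finite pointed complex $Z$, there are two ways of connecting the algebras $\tC(Z)\otimes A_i=A(Z\times X_i,E_i)$. They send a section $a$ to the sections
\begin{align}
(z,x,w)&\mapsto a(z,x)\oplus\big(a(z,x_i)\otimes1\big),\label{e:first}\\
(z,x,w)&\mapsto a(z,x)\oplus\big(a(*,x_i)\otimes1\big),\label{e:second}
\end{align}
respectively. The first system has limit $\tC(Z)\otimes V$. Call the limit of the second $V(Z)$. Both are contravariant homotopy functors of the pointed complex $Z$. We treat them simultaneously.

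\emph{The obstruction introduced at stage $j$.} The bundle $E_j$ has rank $r=2^j$. The isolated point $o_j=(o,\dots,o)$ of $X_j$ gives a direct summand $\iota_j:M_r\to A_j$. Apply Lemma \ref{l:encode} to $Z_j$ and $r$, obtaining $Y_j$, $y_j$ and $\rho_j$. Define
$$\sigma_j:=(f_j^*\otimes\iota_j)(y_j),\qquad\sigma_j':=(g_j^*\otimes\iota_j)(y_j)\qquad\text{in }Y_j(\tC(Z_j')\otimes A_j).$$
These are sections of $Y_j(E_j)$ over $Z_j'\times X_j$. If we restrict them to $Z_j'\times\{o_j\}$ and apply $\rho_j$, we recover $f_j$ and $g_j$. By Remark \ref{r:distinct}, they are $p_j$-distinct.

\emph{The choice of $n_i$.} We arrange the following property by induction on $i$:
\begin{itemize}
\item[$(*_i)$] For each $j\leq i$ and for each of the systems \eqref{e:first} and \eqref{e:second}, the images of $\sigma_j$ and $\sigma_j'$ in $Y_j(\tC(Z_j')\otimes A_i)$ are $p_j$-distinct.
\end{itemize}
We have just checked the case $j=i$, which includes $(*_0)$. Assume $(*_i)$, and choose $x_i$ as density requires. Fix $j\leq i$ and one of the two systems, and let $\sigma,\sigma'$ be the two images at stage $i$. Put $P=Z_j'\times X_i$, and let $F$ be the trivial bundle over $P$ with fibre $(E_i)_{x_i}$. Over $P\times\CP^{n_i}$, the images at stage $i+1$ have the form
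$$\sigma\oplus(\tau\otimes1_H),\qquad\sigma'\oplus(\tau'\otimes1_H),$$
where $\tau$ and $\tau'$ are sections of $Y_j(F)$ that do not depend on $n_i$. By Proposition \ref{p:persist} they are $p_j$-distinct when $n_i$ is large. They are then $p_j$-distinct over all of $Z_j'\times X_{i+1}$. There are only $2(i+1)$ such requirements, so a single $n_i$ meets them all. This gives $(*_{i+1})$ and completes the construction. The algebra $V$ is simple by Lemma \ref{l:simple}.

\emph{Proof of (1) and (2).} By the properties $(*_i)$ and Lemma \ref{l:continuous}(1), the images of $\sigma_j$ and $\sigma_j'$ lie in different path components of $Y_j(\tC(Z_j')\otimes V)$. They are the images of one element of $Y_j(\tC_0(Z_j)\otimes V)$ under $f_j^*\otimes\id_V$ and $g_j^*\otimes\id_V$. By Lemma \ref{l:continuous}(2), these homomorphisms are not asymptotically homotopic. This proves (1). Applying (1) to $\Sigma^kZ'$ and $\Sigma^kZ$ for $k\geq2$, and passing to the colimit over $k$, proves (2).

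\emph{Proof of the last assertion.} The same argument with \eqref{e:second} shows that $Z\mapsto V(Z)$ is a faithful functor from simply connected finite complexes to the asymptotic category. It remains to replace each $V(Z)$ by an isomorphic object that is simple.

Since our system is dense, we can choose points $z_i\in Z$ such that the Villadsen system starting at $(Z,\CC)$, with points $(z_i,x_i)$ and integers $n_i$, is dense. Indeed, list the members of countable bases of all the spaces $Z\times X_k$, consisting of products $O'\times O$, with each member repeated infinitely often. For each one in turn take an unused $i\geq k$ such that $x_i$ projects into $O$, and pick $z_i\in O'$.

The limit $V'(Z)$ of this system is simple. Its connecting maps are obtained from \eqref{e:second} by replacing $*$ with $z_i$. As $Z$ is connected, they are homotopic to the maps \eqref{e:second}. Inductive systems with homotopic connecting maps have shape equivalent limits \cite[Section 4]{Bla}, and shape equivalent separable $C^*$-algebras are isomorphic in the asymptotic category \cite{Dad}. Transporting the functor along isomorphisms $V(Z)\cong V'(Z)$ finishes the proof.
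\end{proof}

Recall that a triangulated category is \emph{algebraic} if it is equivalent to a full triangulated subcategory of the homotopy category of complexes in an additive category.

\begin{cor}\label{c:algebraic}
The triangulated subcategory of $\NSH$ generated by the simple nuclear algebra $V$ is not algebraic.
\end{cor}

\begin{proof}
In an algebraic triangulated category, the identity of the cone of $2\cdot\id$ on any object is annihilated by $2$ \cite{Schwede}. The functor $Z\mapsto\tC_0(Z)\otimes V$ is exact, so up to a shift the cone of $2\cdot\id_V$ is $\tC_0(\mathbb{RP}^2)\otimes V$. The identity of $\mathbb{RP}^2$ has stable order $4$. Now apply Theorem \ref{t:main}(2).
\end{proof}

\subsection{Unitary groups of simple algebras}

\begin{thm}\label{t:unitary}
Let $W$ be a nonempty finite complex, and let $m\geq1$ and $k\geq0$. There is a unital embedding of $\tC(W,M_m)$ in a simple unital AH algebra $A$ such that
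$$\pi_i\U(\tC(W,M_m))\longrightarrow\pi_i\U(A)$$
is injective for all $i\leq k$.
\end{thm}

\begin{proof}
We take for $A$ the limit of a dense Villadsen system starting at $(W,\CC^m)$. Restricted to $X_j\times\{o\}$, the map $\phi_j$ is $a\mapsto a\oplus a(x_j)$. This induces the identity on $\K^1(X_j)$, and the injection $\xi\mapsto\xi+\operatorname{rank}_{x_j}(\xi)\cdot1$ on $\K^0(X_j)$. Hence $\K_*(A_0)\to\K_*(A)$ is injective for every choice of the $n_j$. So the kernel that we have to consider is contained in
$$N_i:=\ker\big([S^i\wedge W_+,\U(m)]\to[S^i\wedge W_+,\U(\infty)]\big).$$
The group $[S^i\wedge W_+,\U(m)]$ is finitely generated and nilpotent. The inclusion $\U(m)\to\U(\infty)$ has a left homotopy inverse after rationalization. Therefore $N_i$ is finite.

A nontrivial element of $N_i$ defines a map $S^i\times W\to\U(m)$ that is not homotopic to the constant map $1$. By Theorem \ref{t:hasse}, the two maps are $p$-distinct for some prime $p$. Regard them as sections of $Y^{\U}(E_0)$ over $S^i\times W$. There are finitely many such pairs for $i\leq k$. By Proposition \ref{p:persist} we can choose each $n_j$ so that all of them stay distinct, at their respective primes, at stage $j+1$. By Lemma \ref{l:continuous}(1), no nontrivial element of $N_i$ dies in $\pi_i\U(A)$.
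\end{proof}

\begin{cor}
There is a simple unital AH algebra $A$ for which $\pi_0\U(A)$ is not abelian.
\end{cor}

\begin{proof}
The commutator map $S^3\times S^3\to S^3=\mathrm{SU}(2)$ is essential \cite{Sam}, and $\U(2)$ retracts onto $\mathrm{SU}(2)$ as a space. Take $W=S^3\times S^3$, $m=2$ and $k=0$.
\end{proof}

\section{Infinite loop spaces as unitary groups}\label{s:loop}

In this section we construct $C^*$-algebras that behave like the spaces of the sphere spectrum, and use them to realize arbitrary countable spectra.

\subsection{The suspension homomorphism}
For $m\geq1$ write $\CC^{m+1}=\CC^m\oplus\CC e$, with $e$ a unit vector. Let
$$D_m:=\{f\in\tC_0((0,1],M_{m+1})\mid f(1)\in M_m\oplus0\}$$
be the mapping cone of the corner inclusion $M_m\to M_{m+1}$. Then $\K_*(D_m)=0$, and the irreducible representations of $D_m$ have dimension $m$ or $m+1$.

The topological group $\U(D_m)$ is the homotopy fibre of $\U(m)\to\U(m+1)$. Its classifying space is therefore the homotopy fibre of $\B\U(m)\to\B\U(m+1)$, that is,
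$$\B\U(D_m)\simeq S^{2m+1}.$$
Since $\U(m)$ is the stabilizer of $e$, the map
$$q_m:\U(D_m)\to\Omega S^{2m+1},\qquad q_m(u)(t):=u(t)e,$$
is a weak equivalence.

To describe $D_{m+1}$, write $\CC^{m+2}=(\CC^m\oplus\CC d)\oplus\CC e$. For $v\in\CC$ with $|v|\leq1$ put $c(v)=\sqrt{1-|v|^2}$. Let $J_v:\CC^{m+1}\to\CC^{m+2}$ be the isometry that is the identity on $\CC^m$ and sends $e$ to $vd+c(v)e$. Define
$$\kappa_m:D_m\to\tC_0(\CC,D_{m+1})=\tC_0(S^2)\otimes D_{m+1}$$
by
$$\kappa_m(f)(v)(t):=\begin{cases}
J_vf(t)J_v^* & \text{if }|v|\leq1,\\
J_{v/|v|}\,f\big((2-|v|)t\big)\,J_{v/|v|}^* & \text{if }1\leq|v|\leq2,\\
0 & \text{if }|v|\geq2,
\end{cases}$$
where $f(0)=0$. In the first case the boundary condition at $t=1$ holds because $f(1)\in M_m$. In the second it holds because the range of $J_{v/|v|}$ is $\CC^m\oplus\CC d$. So $\kappa_m$ is a $*$-homomorphism.

For a topological group $G$ and a finite pointed complex $Z$, the natural map $\B\Map_*(Z,G)\to\Map_*(Z,\B G)$ is a weak equivalence onto the component of the constant map. Thus $\kappa_m$ induces a map
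$$\beta_m:S^{2m+1}\simeq\B\U(D_m)\longrightarrow\Omega^2\B\U(D_{m+1})\simeq\Omega^2S^{2m+3}.$$

\begin{lem}\label{l:suspension}
The equivalences $\B\U(D_m)\simeq S^{2m+1}$ can be chosen so that every $\beta_m$ is homotopic to the double suspension map.
\end{lem}

\begin{proof}
It suffices to prove that $\beta_m$ is an isomorphism on $\pi_{2m+1}$, since the signs can then be adjusted inductively. Equivalently, $\kappa_m$ must induce an isomorphism $\pi_{2m}\U(D_m)\to\pi_{2m+2}\U(D_{m+1})$.

Let $u\in\U(D_m)$ and let $u'=1+\kappa_m(u-1)$ be its image. For $|v|\geq1$ we have $u'(v)(t)e=e$. For $|v|\leq1$ we have $J_v^*e=c(v)e$, and hence
$$u'(v)(t)e=\mu(v,u(t)e),\qquad\text{where }\ \mu(v,y):=e+c(v)J_v(y-e).$$
The map $\mu$ takes the value $e$ when $|v|=1$ or $y=e$. So it defines a map $\mu:S^2\wedge S^{2m+1}\to S^{2m+3}$. Under $q_m$ and $q_{m+1}$, the homomorphism in question is double suspension followed by $\mu_*$.

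We have $\|\mu(v,y)-e\|=c(v)\|y-e\|$, so the only preimage of $-e$ is $(0,-e)$. The derivative of $\mu$ at that point is $(v,\delta)\mapsto-2vd+\delta$, for $\delta$ tangent to $S^{2m+1}$ at $-e$. This is an isomorphism. Therefore $\mu$ has degree $\pm1$.
\end{proof}

\subsection{The realization theorem}

\begin{thm}\label{t:realize}
Let $X$ be a spectrum with countable homotopy groups. There is a separable, nuclear, $\KK$-contractible $C^*$-algebra $A_X$ without nonzero finite-dimensional representations such that $\U(A_X)$ and $\Omega^\infty X$ are weakly equivalent as loop spaces. In particular $\pi_i\U(A_X)\cong\pi_iX$ for all $i\geq0$.
\end{thm}

\begin{proof}
Write $X$ as the homotopy colimit of a sequence of finite spectra $F_j$. The Spanier--Whitehead dual of $F_j$ has the form $\Sigma^{-2m_j}\Sigma^\infty Z_j$ for a finite pointed complex $Z_j$. We are free to replace $(Z_j,m_j)$ by $(Z_j\wedge S^2,m_j+1)$. Doing so often enough for each $j$ in turn, we may assume that $k_j:=m_{j+1}-m_j>0$, that $m_j\geq1$ and $\dim Z_j\leq3m_j$, and that the dual of $F_j\to F_{j+1}$ is represented by a map
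$$h_j:Z_{j+1}\to Z_j\wedge S^{2k_j}.$$

Put $B_j:=\tC_0(Z_j)\otimes D_{m_j}$. Let $A_X$ be the inductive limit along the composites
$$B_j\longrightarrow\tC_0(Z_j\wedge S^{2k_j})\otimes D_{m_{j+1}}\xrightarrow{\ h_j^*\otimes\id\ }B_{j+1},$$
where the first arrow applies $\kappa_{m_j},\dots,\kappa_{m_{j+1}-1}$ in succession.

The algebras $B_j$ are separable and of type I, and their $\K$-theory vanishes. Hence $A_X$ is nuclear, satisfies the universal coefficient theorem, and is $\KK$-contractible. A representation of $A_X$ of dimension $n$ vanishes on $B_j$ as soon as $m_j>n$, so it is zero.

By Subsection \ref{ss:unitary}, $\B\U(A_X)$ is weakly equivalent to the mapping telescope of the spaces $\B\U(B_j)$. These are the base point components of the spaces $\Map_*(Z_j,S^{2m_j+1})$. By Lemma \ref{l:suspension}, the connecting maps are homotopic to $g\mapsto(g\wedge S^{2k_j})\circ h_j$. Consequently the stabilization maps
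$$\Map_*(Z_j,S^{2m_j+1})\longrightarrow\Map_*(Z_j,\Omega^\infty\Sigma^\infty S^{2m_j+1})\simeq\Omega^\infty\Sigma F_j$$
commute up to homotopy with the connecting maps. They are $m_j$-connected, by the Freudenthal suspension theorem and the bound on $\dim Z_j$. So the induced map of telescopes is a weak equivalence from $\B\U(A_X)$ to the base point component of $\Omega^\infty\Sigma X$. Taking loop spaces gives the result.
\end{proof}

\section{Chromatic homology theories on $\Csep$}\label{s:homology}

Following \cite{Thom} (compare \cite[Section 4]{BJM}), a \emph{triangulated homology theory} on $\Csep$ is a homotopy invariant functor to a triangulated category that sends extensions naturally to distinguished triangles. We call it \emph{continuous} if it sends sequential inductive limits to homotopy colimits.

Fix a prime $p$ and a height $h\geq1$. Let $\Phi_h$ be the Bousfield--Kuhn functor from pointed spaces to $T(h)$-local spectra (Appendix \ref{ss:periodic}), and define
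$$\bH_h(A):=\Phi_h\U(A).$$

\begin{thm}\label{t:chromatic}
The functor $\bH_h$ is a continuous triangulated homology theory on $\Csep$, with values in $T(h)$-local spectra. It has the following further properties:
\begin{enumerate}
\item For every spectrum $X$ with countable homotopy groups, $\bH_h(A_X)\simeq L_{T(h)}X$.
\item It vanishes on commutative algebras. If $h\geq2$, it also vanishes on stable algebras and on $\cZ$-stable algebras.
\item There is a simple unital AH algebra on which it does not vanish.
\end{enumerate}
\end{thm}

\begin{proof}
The functor $\U$ preserves homotopies. For an ideal $I\subseteq A$, the map $\U(A)\to\U(A/I)$ is a Serre fibration with fibre $\U(I)$ \cite{Thomsen}. By Subsection \ref{ss:unitary}, $\U$ sends inductive limits to homotopy colimits. The first assertion now follows from Theorem \ref{t:BK}.

(1) Combine Theorems \ref{t:realize} and \ref{t:BK}.

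(2) For commutative $A$, the group $\U(A)$ consists of circle valued functions, so its homotopy groups vanish above degree one. Hence $\Phi_h\U(A)=0$. If $A$ is stable or $\cZ$-stable, then $\U(A)\to\U(A\otimes\cpt)$ is a weak equivalence \cite{Thomsen,Jiang,Hua}. The target is the infinite loop space of a shift of the $\K$-theory spectrum of $A$. That spectrum is a module over complex $\K$-theory, so it is $T(h)$-acyclic for $h\geq2$.

(3) Infinitely many homotopy classes have to survive here, so in place of Proposition \ref{p:persist} we use Villadsen's Euler class argument, in Morava $\K$-theory.

Let $F$ be a finite spectrum of type $h$ with a $v_h$-self map. The evaluation map $F\wedge DF\to S^0$ is nonzero in $K(h)$-cohomology, because $K(h)_*F\neq0$. After suspending $2a-1$ times for a large $a$, we obtain a finite pointed complex $W$ of type $h$, a $v_h$-self map $v:\Sigma^dW\to W$, and a map $g_0:W\to S^{2a-1}$ with $g_0^*(s)\neq0$. Here $s$ is the generator of the reduced $K(h)$-cohomology of the sphere. Since $v$ is a $K(h)$-equivalence, all the maps
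$$g_i:=g_0\circ v^i:W_i:=\Sigma^{id}W\to S^{2a-1}$$
satisfy $g_i^*(s)\neq0$.

Let $A$ be the limit of a dense Villadsen system starting with the trivial line bundle over a point, with $n_j=a2^j$. For a unital algebra $B$, let $L(B)$ be the space of columns $x\in B^a$ with $x^*x=1$, based at the last standard column $e$. Taking the last column of a unitary gives a fibre sequence
$$\U(M_{a-1}(B))\to\U(M_a(B))\to L(B).$$
It suffices to show that $\Phi_hL(A)\neq0$. Indeed, $\bH_h$ is then nonzero on $M_{a-1}(A)$ or on $M_a(A)$, and both are simple unital AH algebras.

The unit gives a map $\iota:S^{2a-1}=L(\CC)\to L(A)$. By Theorem \ref{t:BK} it is enough to prove that no $\iota\circ g_i$ is null-homotopic. Suppose that one is. The space $L(B)$ is a natural deformation retract of $\{x\mid\|x^*x-1\|<1\}$, which is a solution functor in the variable $x-e$. By Lemma \ref{l:continuous}(1), there is therefore a pointed null-homotopy in some $L(A_j)$.

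Restrict to the component $P=\prod_{l<j}\CP^{n_l}$ of $X_j$. There $E_j$ has the trivial line bundle $E_0$ as a summand, and
$$E_j^{\oplus a}=\CC^a\oplus\eta,\qquad\eta=\bigoplus_{l<j}H_l^{\oplus a2^l}.$$
Applying a column in $L(A_j)$ to the unit section of $E_0$ gives a section of the sphere bundle $S(\CC^a\oplus\eta)$. Thus the map
$$W_i\times P\xrightarrow{\ g_i\times\id\ }S^{2a-1}\times P\subseteq S(\CC^a\oplus\eta)$$
is homotopic, relative to $*\times P$, to a map into the section $e$. With this section at infinity, $S(\CC^a\oplus\eta)$ is the fibrewise one point compactification of $\RR^{2a-1}\oplus\eta$. Its $K(h)$-Thom class restricts on $S^{2a-1}\times P$ to $s\times\mathrm{eu}(\eta)$, where $\mathrm{eu}$ denotes the Euler class. It follows that $g_i^*(s)\times\mathrm{eu}(\eta)=0$.

On the other hand, $\mathrm{eu}(\eta)=\prod_{l<j}\mathrm{eu}(H_l)^{n_l}$ is nonzero in $K(h)^*(P)$, and $g_i^*(s)\neq0$. This contradicts the K\"unneth theorem for $K(h)$.
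\end{proof}

\appendix

\section{Results from homotopy theory}\label{a:homotopy}

This appendix states the theorems from classical homotopy theory on which the paper depends.

\subsection{Completion and the Sullivan conjecture}\label{ss:completion}
Fix a prime $p$. Bousfield and Kan \cite[Chapter I]{BK} associate functorially with a space $Y$ a tower of spaces $R_sY$ under $Y$. Its homotopy limit $R_\infty Y$ is the $\FF_p$-completion of $Y$. These functors preserve weak equivalences.

For finite $s$, the space $R_sY$ is a finite homotopy limit of spaces obtained from $Y$ by applying the affine $\FF_p$-linearization functor one or more times. If $Y$ has the homotopy type of a finite complex, then each of these spaces has finitely many components and finite homotopy groups. So the same holds for $R_sY$. Neither connectedness nor nilpotence of $Y$ is needed.

\begin{thm}[{\cite[VI.8.1]{BK}, \cite{Sul}}]\label{t:hasse}
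Let $P$ be a finite complex, and let $Z$ be a simply connected finite complex or a connected compact Lie group. If two maps $P\to Z$ become homotopic in the $\FF_p$-completion of $Z$ for every prime $p$, then they are homotopic.
\end{thm}

This is usually stated for pointed maps from a connected complex to a nilpotent space of finite type. For the targets above, pointed and free homotopy classes agree, and one treats the components of $P$ separately.

The next result is the generalized Sullivan conjecture. The case of a trivial action is due to Miller \cite{Mil}. We use the form proved by Carlsson; see also Dwyer--Miller--Neisendorfer \cite{DMN} and Lannes \cite{Lan}.

\begin{thm}[{\cite{Car}}]\label{t:sullivan}
Let $G$ be a finite $p$-group and $Y$ a finite-dimensional $G$-CW complex. Then the natural map $R_\infty(Y^G)\to(R_\infty Y)^{hG}$ is a weak equivalence.
\end{thm}

\subsection{Periodic homotopy groups}\label{ss:periodic}
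Fix $p$ and $h\geq1$, and let $K(h)$ be Morava $\K$-theory. Finite $p$-torsion complexes of type $h$ exist \cite{Mit}. After enough suspensions, each such complex $W$ has a $v_h$-self map $v:\Sigma^dW\to W$, which is in particular a $K(h)$-equivalence \cite{HS}. The telescope of such a map is denoted $T(h)$. For a pointed space $Y$ one puts
$$v^{-1}\pi_n(Y;W):=\colim_i\,[\Sigma^{n+id}W,Y],\qquad n\in\ZZ.$$

\begin{thm}[{\cite{Bou,Kuhn}}]\label{t:BK}
There is a functor $\Phi_h$ from pointed spaces to $T(h)$-local spectra with natural identifications
$$\Phi_h\Omega^\infty X\simeq L_{T(h)}X,\qquad[\Sigma^n\Sigma^\infty W,\Phi_hY]\cong v^{-1}\pi_n(Y;W).$$
It preserves fibre sequences. It also preserves sequential homotopy colimits, formed in $T(h)$-local spectra.
\end{thm}

A $T(h)$-local spectrum is zero as soon as it receives no nonzero maps from the shifts of $\Sigma^\infty W$. Thus $\Phi_hY=0$ if and only if $v^{-1}\pi_*(Y;W)=0$.

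\begin{thebibliography}{99}

\bibitem{ABS1} G. Arone, I. Barnea and T. M. Schlank, \emph{Noncommutative CW-spectra as enriched presheaves on matrix algebras}, arXiv:2101.09775.

\bibitem{ABS2} G. Arone, I. Barnea and T. M. Schlank, \emph{Suspension spectra of matrix algebras, the rank filtration, and rational noncommutative CW-spectra}, arXiv:2101.09778.

\bibitem{BJM} I. Barnea, M. Joachim and S. Mahanta, \emph{Model structure on projective systems of $C^*$-algebras and bivariant homology theories}, arXiv:1508.04283.

\bibitem{Bla} B. Blackadar, \emph{Shape theory for $C^*$-algebras}, Math. Scand. 56 (1985).

\bibitem{Bou} A. K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Car} G. Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. 103 (1991).

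\bibitem{CH} A. Connes and N. Higson, \emph{D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem{Dad} M. Dadarlat, \emph{Shape theory and asymptotic morphisms for $C^*$-algebras}, Duke Math. J. 73 (1994).

\bibitem{DM} M. Dadarlat and J. McClure, \emph{When are two commutative $C^*$-algebras stably homotopy equivalent?}, Math. Z. 235 (2000).

\bibitem{DN} M. Dadarlat and A. N\'emethi, \emph{Shape theory and (connective) $K$-theory}, J. Operator Theory 23 (1990).

\bibitem{DD} J. Dixmier and A. Douady, \emph{Champs continus d'espaces hilbertiens et de $C^*$-alg\`ebres}, Bull. Soc. Math. France 91 (1963).

\bibitem{DMN} W. Dwyer, H. Miller and J. Neisendorfer, \emph{Fibrewise completion and unstable Adams spectral sequences}, Israel J. Math. 66 (1989).

\bibitem{Good} K. R. Goodearl, \emph{Notes on a class of simple $C^*$-algebras with real rank zero}, Publ. Mat. 36 (1992).

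\bibitem{HS} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem{Hua} S. Hua, \emph{$K$-stability of $\mathcal Z$-stable $C^*$-algebras}, arXiv:2406.11084.

\bibitem{Jiang} X. Jiang, \emph{Nonstable $K$-theory for $\mathcal Z$-stable $C^*$-algebras}, arXiv:math/9707228.

\bibitem{Kuhn} N. J. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. 10 (2008).

\bibitem{Lan} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).

\bibitem{MahNSH} S. Mahanta, \emph{Noncommutative stable homotopy and stable infinity categories}, arXiv:1211.6576.

\bibitem{MahNSp} S. Mahanta, \emph{Symmetric monoidal noncommutative spectra, strongly self-absorbing $C^*$-algebras, and bivariant homology}, arXiv:1403.4130.

\bibitem{MahColoc} S. Mahanta, \emph{Colocalizations of noncommutative spectra and bootstrap categories}, arXiv:1412.8370.

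\bibitem{Mil} H. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984).

\bibitem{Mit} S. A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology 24 (1985).

\bibitem{Phi} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000).

\bibitem{Ror} M. R{\o}rdam, \emph{A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. 191 (2003).

\bibitem{Sam} H. Samelson, \emph{Groups and spaces of loops}, Comment. Math. Helv. 28 (1954).

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, preprint, 2025.

\bibitem{Schwede} S. Schwede, \emph{Algebraic versus topological triangulated categories}, in: Triangulated categories, London Math. Soc. Lecture Note Ser. 375, 2010.

\bibitem{Sul} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).

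\bibitem{Thom} A. Thom, \emph{Connective $E$-theory and bivariant homology for $C^*$-algebras}, Ph.D. thesis, M\"unster, 2003.

\bibitem{Thomsen} K. Thomsen, \emph{Nonstable $K$-theory for operator algebras}, $K$-Theory 4 (1991).

\bibitem{Toms} A. S. Toms, \emph{On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. 167 (2008).

\bibitem{Vil1} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. 154 (1998).

\bibitem{Vil2} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. 12 (1999).

\bibitem{Vil3} J. Villadsen, \emph{Comparison of projections and unitary elements in simple $C^*$-algebras}, J. Reine Angew. Math. 549 (2002).

\bibitem{Weiss} M. Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. 347 (1995).

\end{thebibliography}

\end{document}
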